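\documentclass[a4paper]{amsart}
\usepackage[totalwidth=16cm,totalheight=23cm]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cML}{\mathcal{ML}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Equidistribution of earthquakes on Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every closed hyperbolic surface $X$, almost every earthquake path starting at $X$ equidistributes in moduli space, with a power saving error term. We also prove that the earthquake flow is polynomially mixing. The proofs use a quantitative continuity estimate for Mirzakhani's conjugacy with the horocycle flow, together with the Earthquake Theorem, which lets one move the origin of a long earthquake while keeping its endpoint fixed. As an application we count globally hyperbolic anti-de Sitter 3-manifolds by volume.
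\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{The Earthquake Theorem and the earthquake flow.}

Let $S$ be a closed oriented surface of genus $g\geq 2$, with mapping class group $\Mod$. Its Teichm\"uller space $\cT$ and its space of measured laminations $\cML$ both have dimension $n=6g-6$. We write $E_\lambda X$ for the image of $X\in\cT$ under the right earthquake along $\lambda\in\cML$, and $E_{-\lambda}X$ for its image under the left earthquake. When $\lambda$ is a simple closed geodesic with weight $w$, these are the two Fenchel--Nielsen twists of length $w$.

\begin{teo}[Thurston, see \cite{Ke}]\label{tm:thurston}
For each $X\in\cT$, the map $\lambda\mapsto E_\lambda X$ is a homeomorphism from $\cML$ to $\cT$.
\end{teo}

Mess \cite{Me} recovered this theorem from anti-de Sitter geometry. Bonsante, Krasnov and Schlenker \cite{BKS} extended it to surfaces with geodesic boundary, using multi-black holes. The theorem says that the earthquake rays from $X$ sweep out Teichm\"uller space exactly once. We study what these rays do after projection to moduli space.

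The rays are the orbits of the \emph{earthquake flow}
\[
E^t(X,\lambda)=(E_{t\lambda}X,\lambda)\qquad\text{on}\qquad \cP=\{(X,\lambda)\in\cT\times\cML~|~\ell_X(\lambda)=1\},
\]
where $\ell_X$ denotes hyperbolic length. Write the Thurston measure on $\cML$ in polar coordinates $\mu=t\lambda$ as $d\mu=nt^{n-1}dt\,d\nu_X(\lambda)$. This defines a measure $\nu_X$ on the sphere $\{\ell_X=1\}$, and we denote its total mass by $B(X)$. Let $dX$ be the Weil--Petersson volume. Mirzakhani \cite{Mi1} showed that $d\nu_X\,dX$ induces a finite, invariant and ergodic measure on $\cP/\Mod$. We normalize it to a probability measure $m$.

To state error terms we need a distance. For $p=(X,\lambda)$ and $p'=(X',\lambda')$ in $\cT\times\cML$, set
\[
D(p,p')=\sup_\gamma\ \max\left\{\left|\log\frac{\ell_X(\gamma)}{\ell_{X'}(\gamma)}\right|,\ \left|\log\frac{\ell_X(\gamma)+i(\lambda,\gamma)}{\ell_{X'}(\gamma)+i(\lambda',\gamma)}\right|\right\},
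\]
where $\gamma$ ranges over all essential closed curves and $i$ is the intersection number. Let $d(p,p')\geq D(p,p')$ be the infimum of the $D$-diameters of paths from $p$ to $p'$. Both distances are $\Mod$-invariant and induce the usual topology. An \emph{observable} is a bounded $\Mod$-invariant function $f$ on $\cP$ which is Lipschitz for $d$. Its norm $\|f\|$ is $\sup|f|$ plus its Lipschitz constant. Bounded invariant functions which are Lipschitz for $D$ are observables, and so are smooth compactly supported functions on moduli space. Observables need not have compact support.

\subsubsection*{Earthquakes from a given surface.}

Ergodicity tells us nothing about the rays from a prescribed surface, since they form a set of measure zero. Our main result is that no surface is exceptional.

\begin{teo}\label{tm:main}
There is $\kappa>0$, depending only on $g$, with the following property. For every $X\in\cT$ and every observable $f$, for $\nu_X$-almost every $\lambda$,
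\[
\frac1T\int_0^T f\big(E^t(X,\lambda)\big)\,dt=\int f\,dm+O(T^{-\kappa})\qquad\text{as }T\to\infty,
\]
with an implied constant depending on $X$, $f$ and $\lambda$. In particular, for every $X$ and almost every $\lambda$, the path $t\mapsto E_{t\lambda}X$ equidistributes in moduli space with respect to the probability measure proportional to $B(Y)\,dY$.
\end{teo}

Some directions have to be excluded, since the earthquake along a simple closed geodesic is periodic in moduli space. The theorem is similar in form to that of Chaika and Eskin \cite{CE}, according to which every translation surface is generic for the Teichm\"uller geodesic flow in almost every direction. Their proof depends on a classification of invariant measures. None is available for the earthquake flow, and the closely related horocycle flow has very irregular orbits \cite{CSW}.

\subsubsection*{The rate of mixing.}

Mirzakhani's work implies that the earthquake flow is mixing. Bonnafoux \cite{Bx} proved that the rate is at best polynomial. To our knowledge no bound in the other direction was known. We show that the rate is indeed polynomial.

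\begin{teo}\label{tm:mixing}
There are $C,\kappa>0$, depending only on $g$, such that for all observables $f_1,f_2$ and all $t\in\R$,
\[
\left|\int f_1\cdot (f_2\circ E^t)\,dm-\int f_1\,dm\int f_2\,dm\right|\leq C\,\|f_1\|\,\|f_2\|\,(1+|t|)^{-\kappa}.
\]
\end{teo}

The link between the two theorems is the equidistribution of large earthquake balls with a fixed center.

\begin{teo}\label{tm:balls}
There is $\kappa>0$, depending only on $g$, such that for every $X\in\cT$, every observable $f$ and every $T\geq1$,
\[
\left|\frac{1}{B(X)T^n}\int_{\ell_X(\mu)\leq T} f\Big(E_\mu X,\frac{\mu}{\ell_X(\mu)}\Big)\,d\mu-\int f\,dm\right|\leq C_X\,\|f\|\,T^{-\kappa}.
\]
\end{teo}

\subsubsection*{Mirzakhani's map.}

Mirzakhani \cite{Mi1} constructed a measurable conjugacy $\Phi$ from the earthquake flow to the horocycle flow on unit area quadratic differentials. It is defined on the subset $\cP^\circ\subset\cP$ where the lamination is maximal. The horocycle flow mixes polynomially, by work of Avila and Resende \cite{AR} and Ratner \cite{Ra}, but a merely measurable conjugacy does not carry rates. The difficulty cannot be removed by choosing a better map: Arana-Herrera and Wright \cite{AW} proved that there is no orbifold conjugacy between the two flows.

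The closest earlier work is that of Calderon and Farre \cite{CF1,CF2}. They extended $\Phi$ to all laminations, established continuity properties of the extension and of its inverse, and used them to transfer equidistribution theorems from flat to hyperbolic surfaces. What we need is a polynomial modulus of continuity, in both directions, outside a set of polynomially small measure. Below, $d_\cQ$ is the Avila--Gou\"ezel--Yoccoz distance, recalled in Section \ref{sc:flat}.

\begin{teo}\label{tm:regular}
There is $a>0$, depending only on $g$, such that for every small enough $\delta>0$ there is a $\Mod$-invariant Borel set $\cG_\delta\subset\cP^\circ$, of measure at least $1-\delta^a$, with the following property. For all $p\in\cG_\delta$ and all $p'\in\cP^\circ$:
\begin{enumerate}
\item if $d(p,p')\leq\delta$, then $d_\cQ(\Phi(p),\Phi(p'))\leq\sqrt\delta$;
\item if $d_\cQ(\Phi(p),\Phi(p'))\leq\delta$, then $d(p,p')\leq\sqrt\delta$.
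\end{enumerate}
\end{teo}

Only $p$ is required to be typical. This matters for Theorem \ref{tm:main}, where $p'$ is drawn from a singular measure.

\subsubsection*{The idea of the proof.}

In train track coordinates, the length $\ell_X$ is a convex function on $\cML$, and $\Phi$ sends $(X,\lambda)$ to the pair formed by $\lambda$ and the gradient of $\ell_X$ at $\lambda$. Near a typical $\lambda$ this function is almost linear, with an error smaller than any power of the size of the chart. Convexity then makes the gradient stable under perturbations of $X$ and $\lambda$, which gives the first half of Theorem \ref{tm:regular}. For the second half, we move the gradient in any required direction by composing $n$ small earthquakes, and we correct the error with Brouwer's theorem. Theorem \ref{tm:mixing} follows.

To pass to a single surface we use Theorem \ref{tm:thurston}. If $X'$ is close to $X$, every earthquake from $X$ ends at the same point as exactly one earthquake from $X'$. This correspondence preserves the Thurston measure, and two long earthquakes which correspond arrive in nearly the same direction. So the center of a ball can be smeared out, and mixing applies. This follows the pattern of the thickening argument of Margulis and of the wavefront lemma of Eskin and McMullen \cite{EMc}, with the Earthquake Theorem in place of the stable foliation.

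An application to anti-de Sitter manifolds is given in Section \ref{sc:ads}.

\section{Earthquakes and length functions}

From now on $C$ and $c$ denote positive constants which depend only on $g$ and may change from line to line. The constants $C_X$ may also depend on $X$.

\subsection{Basic estimates.}

Let $d_L(X,X')=\sup_\gamma|\log(\ell_X(\gamma)/\ell_{X'}(\gamma))|$. This distance on $\cT$ is locally bi-Lipschitz to any smooth one. For every closed curve $\gamma$,
\begin{equation}\label{eq:quake}
|\ell_{E_{\pm\lambda}X}(\gamma)-\ell_X(\gamma)|\leq i(\lambda,\gamma),\qquad |\ell_{E_{\pm\lambda}X}(\gamma)-i(\lambda,\gamma)|\leq\ell_X(\gamma),
\end{equation}
see \cite{Ke} and \cite[Lemma 7.1]{BS}. Let $\sys(X)$ be the length of the shortest closed geodesic. Two geodesic segments shorter than $\sys(X)/2$ cross at most once, so
\begin{equation}\label{eq:inter}
i(\lambda,\gamma)\leq C\,\sys(X)^{-2}\,\ell_X(\lambda)\,\ell_X(\gamma).
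\end{equation}
Inequalities of this kind extend by continuity from closed curves $\gamma$ to geodesic currents \cite{Bo88}. This applies to measured laminations, and to the Liouville current $L_X$, for which $i(L_X,\cdot)=\ell_X$ and $\ell_X(L_X)$ depends only on $g$.

By \cite[Proposition 3.6]{Mi2}, $B(X)$ is at most a constant times the product of the inverse lengths of the short geodesics of $X$. Integrating in Fenchel--Nielsen coordinates gives
\begin{equation}\label{eq:thin}
m\{\sys(X)<\eps\}\leq C\eps.
\end{equation}

\subsection{Lengths in train track coordinates.}

Let $\tau$ be a maximal birecurrent train track \cite{PH}. Let $W$ be the $n$-dimensional space of real weights on its branches satisfying the switch conditions, and let $\omega$ be the Thurston symplectic form on $W$. A positive weight $y$ defines a measured lamination $\lambda(y)$. The map $y\mapsto\lambda(y)$ is a chart of $\cML$, in which the Thurston measure is a fixed multiple of the symplectic volume. We call $y$ \emph{maximal} if the complement of $\lambda(y)$ consists of ideal triangles. Almost every positive $y$ is maximal.

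\begin{prop}\label{pr:length}
\begin{enumerate}
\item For each $X$, the function $y\mapsto\ell_X(\lambda(y))$ is convex.
\item It is differentiable at every maximal $y$. Write its differential there as $\omega(G(X,y),\cdot)$, with $G(X,y)\in W$.
\item For $y$ maximal, $X\mapsto G(X,y)$ is a real analytic embedding of $\cT$ in $W$. It pulls $\omega$ back to a fixed nonzero multiple of the Weil--Petersson form.
\end{enumerate}
\end{prop}

These facts are known. For (1), which is also used in \cite{EMM}, take two multicurves carried by $\tau$ and in minimal position. The sum of their weights is obtained by smoothing their crossings, and the same smoothing can be performed on their geodesic representatives. So the length is subadditive, and it is also homogeneous and continuous. For (2) and (3), Bonahon \cite{Bo97} identifies the derivative of the length with the length of a transverse cocycle. By \cite{Bo96}, $G(X,y)$ is then, up to normalization, the shearing cocycle of $X$ along $\lambda(y)$, and shearing cocycles embed $\cT$. The last assertion is the theorem of S\"ozen and Bonahon \cite{SB}.

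\subsection{The horocyclic foliation.}

Let $\lambda$ be a maximal measured lamination on $X$. Each complementary triangle consists of a central region and three spikes foliated by horocyclic arcs. These arcs extend across $\lambda$ to Thurston's \emph{horocyclic foliation} $F_\lambda(X)$, whose transverse measure is arc length along $\lambda$ \cite{Th}. This measure is everywhere bounded by arc length, so that \cite{Pa}
\begin{equation}\label{eq:horo}
i(\mu,F_\lambda(X))\leq\ell_X(\mu)\quad\text{for every closed curve or lamination }\mu,\text{ with equality for }\mu=\lambda.
\end{equation}

Let $\cQ$ be the space of marked holomorphic quadratic differentials on $S$ with simple zeros. We view them as flat surfaces, with local coordinates $z$ defined up to sign and translation. The group $SL_2(\R)$ acts on $\cQ$. We write $u_t$ for the matrix $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $r_\vartheta$ for the rotation of angle $\vartheta$. Let $\Phi(X,\lambda)$ be the differential with horizontal foliation $\lambda$ and vertical foliation $F_\lambda(X)$. Its area is $\ell_X(\lambda)$.

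\begin{teo}[Thurston \cite{Th}, Mirzakhani \cite{Mi1}]\label{tm:mirz}
The map $\Phi$ is a $\Mod$-equivariant bijection from the set of pairs $(X,\lambda)$ with $\lambda$ maximal onto the set of $q\in\cQ$ without horizontal saddle connections. With suitable orientation conventions, $\Phi(E_{t\lambda}X,\lambda)=u_t\,\Phi(X,\lambda)$. The image of $m$ is the Masur--Veech probability measure on unit area differentials.
\end{teo}

The flat surface $q=\Phi(X,\lambda)$ is obtained from $X$ by collapsing each central region to a zero, and each horocyclic arc in a spike to a point. Leaves of $\lambda$ map isometrically to horizontal leaves. Spikes map to horizontal \emph{separatrices}, that is, horizontal rays issued from the zeros. The \emph{depth} of a point on a separatrix is its distance from the zero, measured along the separatrix. The horocyclic arc over a point of depth $h$ has length $e^{-h}$.

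\begin{lem}\label{lm:path}
Let $\gamma$ be a closed polygonal path in $q=\Phi(X,\lambda)$ which avoids the zeros and has no side contained in a separatrix. Let $h_1,h_2,\dots$ be the depths of the points where it meets the separatrices. Then
\[
\ell_X(\gamma)\leq\int_\gamma|d\Re z|+\sum_j e^{-h_j}.
\]
\end{lem}

\begin{proof}
Suppose first that the sides are horizontal or vertical. A horizontal side lifts to a segment of $\lambda$ of the same length. A vertical side lifts to an arc of a horocyclic leaf. This arc meets $\lambda$ in a set of length zero, so its length is the sum of the lengths $e^{-h_j}$ of its pieces in the spikes.

In general, approximate each side by a monotone staircase. The number of crossings with depth in $[k,k+1]$ is bounded independently of $k$ and of the approximation, so the sums pass to the limit.
\end{proof}

\section{Triangulated flat surfaces}\label{sc:flat}

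\subsection{Charts.}

Let $\Delta$ be a triangulation of $q\in\cQ$ by saddle connections, none of them horizontal. Write the holonomy of an edge $e$ as $z_e=x_e+iy_e$, choosing the sign so that the \emph{height} $y_e$ is positive. In each triangle, the holonomy of the tallest edge is the sum of the other two. These relations are the switch conditions of the train track $\tau$ dual to $\Delta$. This track is maximal because the zeros are simple. It is birecurrent because it carries the horizontal foliation and can be drawn transverse to the vertical one. Thus $x=(x_e)$ and $y=(y_e)$ belong to the weight space $W$ of $\tau$, which we equip with the sup norm $|\cdot|$.

Conversely, let $(x,y)\in W\times W$ be such that all heights and all areas of triangles are positive. Gluing the triangles gives a surface $q(x,y)\in\cQ$, and these are period coordinates on $\cQ$. The horizontal foliation of $q(x,y)$ is $\lambda(y)$. Its vertical foliation depends only on $x$, and we denote it by $F(x)$. Normalizing $\omega$ appropriately, we have
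\begin{equation}\label{eq:area}
i(F(x),\lambda(y))=\mathrm{area}\,q(x,y)=\omega(x,y).
\end{equation}
There are finitely many combinatorial types of triangulations, so $\omega$ is uniformly non-degenerate.

When $y$ is maximal, we define $X(x,y)\in\cT$ by $\Phi(X(x,y),\lambda(y))=q(x,y)$. By \eqref{eq:horo} and \eqref{eq:area}, the linear form $\omega(x,\cdot)$ touches the length function of $X(x,y)$ from below at $y$. Hence
\begin{equation}\label{eq:grad}
G(X(x,y),y)=x.
\end{equation}
Theorem \ref{tm:mirz} gives
\begin{equation}\label{eq:transl}
E_{t\lambda(y)}X(x,y)=X(x+ty,y).
\end{equation}

The distance $d_\cQ$ of \cite{AGY} is the path metric of the following norm. A tangent vector $v$ to $\cQ$ has norm $\|v\|=\sup_\sigma|v(\sigma)|/|\sigma|$, where $\sigma$ ranges over the saddle connections, $|\sigma|$ is the length of $\sigma$, and $v(\sigma)$ is the derivative of its holonomy. It follows from the definition that
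\begin{equation}\label{eq:agy}
d_\cQ(q,r_\vartheta q)\leq|\vartheta|,\qquad d_\cQ(u_tq,u_tq')\leq(1+|t|)^2\,d_\cQ(q,q').
\end{equation}

\subsection{Good triangulations.}

Each triangle of $\Delta$ has a vertex of intermediate height. The horizontal segment from that vertex to the tallest edge is the \emph{axis} of the triangle. Every separatrix begins with an axis.

\begin{defi}
The triangulation $\Delta$ is \emph{$\eps$-good} if its edges have length at most $1/\eps$ and height at least $\eps$, its triangles have area at least $\eps$, and its axes have length at least $R=(\log\eps)^2$.
\end{defi}

\begin{lem}\label{lm:good}
The set of unit area differentials with no $\eps$-good triangulation has Masur--Veech measure at most $C\eps^{1/5}$.
\end{lem}

\begin{proof}
We may assume that $\eps=\eta^{10}$ is small. By the Siegel--Veech formula \cite{Ve,EMa}, the probability that some saddle connection has holonomy in a given planar set is at most $C$ times the area of that set. So, outside a set of measure $C\eta^2$, a surface has no saddle connection shorter than $\eta$, and none of length at most $C/\eta$ and height less than $\eta^3$.

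The Delaunay triangles of such a surface have circumradius at most $C/\eta$ \cite{MS}. Their areas are therefore at least $c\eta^4$, and their axes have length at least $c\eta^5$. Now apply the matrix $\mathrm{diag}(\eta^{-6},\eta^6)$, which preserves the measure. The new triangulation has edges of length at most $C\eta^{-7}$ and height at least $\eta^9$. The areas are unchanged, and the axes have length at least $c/\eta$. So it is $\eps$-good.
\end{proof}

\section{The regularity of Mirzakhani's map}

In this section $\eps$ is small. We fix $p_0=(X_0,\lambda_0)\in\cP^\circ$ such that $\sys(X_0)\geq\eps$ and $q_0=\Phi(p_0)$ has an $\eps$-good triangulation $\Delta$. Write $q_0=q(x_0,y_0)$, and set
\[
\rho=\eps^6,\qquad \theta=e^{-R/5}.
\]
Note that $\theta$ is eventually smaller than any given power of $\eps$. The \emph{box} is the set of $(x,y)$ with $|x-x_0|\leq\rho$ and $|y-y_0|\leq\rho$. The \emph{half box} is defined in the same way with $\rho/2$.

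On the box, the bounds in the definition of a good triangulation hold up to a factor $2$, and the total area is at most $2$. Two surfaces of the box whose coordinates differ by at most $r$ are related by a map which is affine on each triangle, with derivative within $C\eps^{-2}r$ of the identity. Consequently, on the box,
\begin{equation}\label{eq:norms}
c\,\eps\,|v|\leq\|v\|\leq C\eps^{-2}|v|.
\end{equation}

\subsection{The length function is almost linear.}

\begin{lem}\label{lm:linear}
Let $(x,y)$ be in the box, with $y$ maximal, and let $X=X(x,y)$. Then for all $(x',y')$ in the box,
\[
0\leq\ell_X(\lambda(y'))-\omega(x,y')\leq\theta\qquad\text{and}\qquad \ell_X(F(x'))\leq\eps^{-C}.
\]
\end{lem}

\begin{proof}
The lower bound follows from \eqref{eq:horo} and \eqref{eq:area}.

The triangles of $q=q(x,y)$ have altitudes at least $c\eps^2$. So a segment of length $c\eps^2$ lies in the star of a vertex, and a horizontal segment of length $1$ passes through triangles at most $\eps^{-C}$ times. It follows that a straight segment inside a triangle meets the separatrices in at most $\eps^{-C}$ points with depth in $[k,k+1]$, for each $k$. If all the points where it meets them have depth at least $h$, its contribution to the sum in Lemma \ref{lm:path} is therefore at most $\eps^{-C}e^{-h}$.

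By continuity we may assume that $y'$ is rational, so that the regular horizontal leaves of $q(x,y')$ are closed. Carry them to $q$ by the piecewise affine map, which preserves $d\Re z$. They become closed polygonal paths, made of chords of the triangles with slope at most $C\rho\eps^{-2}$. The integral of $\int|d\Re z|$ over these paths, with respect to the transverse measure, is $\omega(x,y')$. The total transverse measure of the chords is at most $C/\eps$.

A point of a separatrix which is neither a zero nor on an axis has depth at least $R/2$. So only the chords which cross an axis can meet the separatrices at a small depth. Consider such a chord. Its endpoints are at height at most $C\rho\eps^{-3}$ above or below the axis. The edges of the triangle have slope at least $c\eps^2$, so these endpoints are within $C\rho\eps^{-5}<1$ of the two ends of the axis. Replace the chord by the two segments joining its endpoints to the midpoint of the axis. This changes neither the homotopy class of the path nor $\int|d\Re z|$, because $\Re z$ is still monotone along the new arc.

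After this modification, all the paths meet the separatrices at depth at least $R/4$. Apply Lemma \ref{lm:path} and integrate over the leaves:
\[
\ell_X(\lambda(y'))\leq\omega(x,y')+\eps^{-C}e^{-R/4}\leq\omega(x,y')+\theta.
\]

For the last inequality, take $x'$ rational and carry the vertical leaves of $q(x',y)$ to $q$. Each chord contributes at most $\eps^{-C}$ to the bound of Lemma \ref{lm:path}, and the total measure of the chords is again at most $C/\eps$.
\end{proof}

\subsection{From hyperbolic metrics to periods.}

\begin{lem}\label{lm:forward}
Let $(x,y)$ be in the half box, with $y$ maximal. Let $X'\in\cT$ satisfy $d_L(X',X(x,y))\leq\eta$, where $0\leq\eta\leq\rho^3$. Let $y'$ be maximal, with $|y'-y_0|\leq\rho/2$. Then $X'=X(x',y')$ for some $x'$ with
\[
|x'-x|\leq C(\eta+\theta)/\rho.
\]
\end{lem}

\begin{proof}
The function $w\mapsto\ell_{X'}(\lambda(w))-\omega(x,w)$ is convex. By Lemma \ref{lm:linear}, its absolute value is at most $C(\eta+\theta)$ on the ball $|w-y_0|\leq\rho$. So its differential at $y'$ has norm at most $C(\eta+\theta)/\rho$. In other words, $x'=G(X',y')$ satisfies the stated bound, and in particular $(x',y')$ is in the box. By \eqref{eq:grad}, $G(X(x',y'),y')=x'=G(X',y')$. Since $G(\cdot,y')$ is injective, $X'=X(x',y')$.
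\end{proof}

With $\eta=0$, the lemma says that changing $y$ while keeping the hyperbolic metric fixed moves $x$ by at most $C\theta/\rho$.

\subsection{From periods to hyperbolic metrics.}

\begin{lem}\label{lm:backward}
There is $K$, depending only on $g$, with the following property. Suppose that $\theta\leq r\leq\eps^K$, that $|x-x_0|\leq r$, and that $y$ is maximal with $|y-y_0|\leq\rho/2$. Then $X(x,y)$ is joined to $X_0$ by a path of $d_L$-diameter at most $\eps^{-K}r$.
\end{lem}

\begin{proof}
Choose maximal weights $y_1,\dots,y_n$ within $\rho/2$ of $y_0$ such that the linear map
\[
\Lambda:\R^n\to W,\qquad \Lambda(t)=\sum t_jy_j,
\]
and its inverse both have norm at most $\eps^{-C}$. For instance, take small perturbations of the $y_0+\rho e_j/4$, where $(e_j)$ is a Euclidean orthonormal basis of $W$ with $e_1$ a positive multiple of $y_0$. For $t\in\R^n$ set
\[
X_t=E_{t_n\lambda(y_n)}\cdots E_{t_1\lambda(y_1)}X_0.
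\]
The laminations $\lambda(y_j)$ have length at most $3$ on $X_0$, by Lemma \ref{lm:linear}. So \eqref{eq:quake} and \eqref{eq:inter} give, for every closed curve $\gamma$,
\begin{equation}\label{eq:speed}
|\ell_{X_t}(\gamma)-\ell_{X_0}(\gamma)|\leq C\eps^{-2}\,|t|\,\ell_{X_0}(\gamma).
\end{equation}

Suppose that $|t_j||y_j|\leq\rho/4n$ for all $j$, and follow the $n$ earthquakes in turn. Before the $j$-th one, use Lemma \ref{lm:forward} with $\eta=0$ to write the current surface in the form $X(\cdot,y_j)$. This changes the first coordinate by at most $C\theta/\rho$. By \eqref{eq:transl}, the earthquake then adds exactly $t_jy_j$ to that coordinate. After the last earthquake, pass in the same way from $y_n$ to $y$. All these points stay in the half box, and we obtain
\[
X_t=X(\xi(t),y),\qquad |\xi(t)-x_0-\Lambda(t)|\leq C_1\theta/\rho,
\]
for some constant $C_1$. The map $\xi(t)=G(X_t,y)$ is continuous.

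Let $r'=r+C_1\theta/\rho$, so that $r'\leq Cr/\rho$. If $K$ is large, the above applies to $t=\Lambda^{-1}(v)$ whenever $|v|\leq r'$. The continuous map $v\mapsto v+x-\xi(\Lambda^{-1}v)$ sends the ball $|v|\leq r'$ to itself, so it has a fixed point. This gives $t$ with $X_t=X(x,y)$ and $|t|\leq\eps^{-C}r$. By \eqref{eq:speed} the path $(X_{st})_{0\leq s\leq1}$ has the required diameter, after increasing $K$ if necessary.
\end{proof}

\subsection{Proof of Theorem \ref{tm:regular}.}

Write $\delta=\eps^N$, where $N$ is a large constant depending only on $g$. The exponents $C$ below do not depend on $N$. For $\delta$ small we have $\theta\leq\delta$. Let $\cG_\delta$ be the set of points $p_0$ satisfying the assumptions made at the start of this section. By \eqref{eq:thin}, Lemma \ref{lm:good} and Theorem \ref{tm:mirz}, its complement has measure at most $C\eps^{1/5}$. Let $p_0\in\cG_\delta$ and $p'=(X',\lambda')\in\cP^\circ$.

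(1) Suppose that $d(p_0,p')\leq\delta$, and choose a path $(X_s,\lambda_s)$ from $p_0$ to $p'$ of $D$-diameter at most $2\delta$. Along this path
\[
|i(\lambda_s,\mu)-i(\lambda_0,\mu)|\leq C\delta\,\big(\ell_{X_0}(\mu)+i(\lambda_0,\mu)\big)\qquad\text{for all }\mu\in\cML.
\]
As long as $\lambda_s=\lambda(y_s)$ with $|y_s-y_0|\leq\rho$, we can take $\mu=F(x)$ with $|x-x_0|\leq\rho$. Then \eqref{eq:area} and Lemma \ref{lm:linear} give $|\omega(x,y_s-y_0)|\leq\eps^{-C}\delta$. This holds for all $x$ in a ball of radius $\rho$, so $|y_s-y_0|\leq\eps^{-C}\delta<\rho/2$.

By continuity the path never leaves the chart, and $\lambda'=\lambda(y')$ with $|y'-y_0|\leq\eps^{-C}\delta$. By Lemma \ref{lm:forward}, $X'=X(x',y')$ with $|x'-x_0|\leq\eps^{-C}\delta$. Finally \eqref{eq:norms} gives $d_\cQ(q_0,\Phi(p'))\leq\eps^{-C}\delta$, which is at most $\sqrt\delta$ if $N$ is large.

(2) Suppose that $d_\cQ(q_0,\Phi(p'))\leq\delta$. By \eqref{eq:norms}, a path of length at most $2\delta$ starting at $q_0$ stays in the box. So $\Phi(p')=q(x',y')$, with $|x'-x_0|$ and $|y'-y_0|$ at most $C\delta/\eps$. By Lemma \ref{lm:backward}, $X'$ is joined to $X_0$ by a path of $d_L$-diameter at most $\eps^{-C}\delta$.

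It remains to move the lamination, which we do along the segment from $y_0$ to $y'$. Let $y$ be a point of this segment and let $\gamma$ be a closed curve. The flat geodesic representative of $\gamma$ realizes its intersection numbers with both the horizontal and the vertical foliation. By \eqref{eq:horo}, its length in $q_0$ is thus at most $\ell_{X_0}(\gamma)+i(\lambda_0,\gamma)$. Comparing $q_0$ and $q(x_0,y)$ through the piecewise affine map and its inverse, we get
\[
|i(\lambda(y),\gamma)-i(\lambda_0,\gamma)|\leq\eps^{-C}\delta\,\big(\ell_{X_0}(\gamma)+i(\lambda_0,\gamma)\big).
\]
Hence $d(p_0,p')\leq\eps^{-C}\delta\leq\sqrt\delta$. \qed

\subsection{Proof of Theorem \ref{tm:mixing}.}

The action of $SL_2(\R)$ on the moduli space of unit area quadratic differentials, with the Masur--Veech measure, has a spectral gap \cite{AR} (see also \cite{AGY}). By the decay of matrix coefficients \cite{Ra}, there is therefore $\kappa_0>0$ such that, for all $M\in SL_2(\R)$ and all functions $F_1,F_2$ of mean zero,
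\begin{equation}\label{eq:ratner}
\left|\int F_1\cdot(F_2\circ M)\right|\leq C\,\|M\|^{-\kappa_0}\prod_{j=1,2}\big(\|F_j\|_2+\|\partial_\vartheta F_j\|_2\big).
\end{equation}
Here $\partial_\vartheta$ is the derivative along the rotations.

We may assume that $f_j$ has mean zero and that $\|f_j\|\leq1$. Let $F_j=f_j\circ\Phi^{-1}$. Fix a small $\delta$ and $|\vartheta|\leq\delta$. For almost every $q\in\Phi(\cG_\delta)$, the surface $r_\vartheta q$ lies in $\Phi(\cP^\circ)$. By \eqref{eq:agy} and Theorem \ref{tm:regular}(2), we then have $|F_j(r_\vartheta q)-F_j(q)|\leq\sqrt\delta$. So $\|F_j\circ r_\vartheta-F_j\|_2\leq C\delta^b$ for some $b>0$ depending only on $g$.

The average $\delta^{-1}\int_0^\delta F_j\circ r_\vartheta\,d\vartheta$ has mean zero, is within $C\delta^b$ of $F_j$ in $L^2$, and has rotational derivative of norm at most $2/\delta$. Applying \eqref{eq:ratner} to these averages gives
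\[
\left|\int F_1\cdot(F_2\circ M)\right|\leq C\big(\delta^b+\delta^{-2}\|M\|^{-\kappa_0}\big).
\]
Take $M=u_t$ with $|t|$ large and $\delta=\|M\|^{-\kappa_0/3}$, and conclude with Theorem \ref{tm:mirz}. \qed

\begin{remark}
Thurston's stretch flow multiplies $F_\lambda(X)$ by $e^t$. After rescaling $\lambda$ to unit length, $\Phi$ conjugates it to the action of $\mathrm{diag}(e^t,e^{-t})$. The same proof therefore shows that this flow is exponentially mixing on observables.
\end{remark}

\section{The earthquake map}

For $X\neq Y$ in $\cT$, let $\mu(X,Y)$ be the lamination such that $E_{\mu(X,Y)}X=Y$. It depends continuously on $(X,Y)$, by Theorem \ref{tm:thurston} and invariance of domain. Its length is the same on $X$ and on $Y$, and we denote it by $s(X,Y)$. The earthquake arrives at the point
\[
p(X,Y)=\Big(Y,\frac{\mu(X,Y)}{s(X,Y)}\Big)\in\cP.
\]

\subsection{The earthquake map preserves volume.}

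\begin{prop}\label{pr:volume}
There is $c_0>0$, depending only on $g$, such that for every $X\in\cT$ the map $\mu\mapsto E_\mu X$ sends the Thurston measure to $c_0$ times the Weil--Petersson volume.
\end{prop}

We deduce this from a theorem of Scarinci and Schlenker \cite{SS}. Let $J:\cT\times\cML\to T^*\cT$ send $(X,\lambda)$ to the differential at $X$ of the length of $\lambda$. This map is a homeomorphism. Their theorem states that
\[
J(X,\lambda)\mapsto(E_{-\lambda}X,E_\lambda X)
\]
is a $C^1$ map from $T^*\cT$ to $\cT\times\cT$, which is symplectic up to a constant factor for the canonical form and the difference of the Weil--Petersson forms. To use it we must know that $J$ behaves well with respect to measures. The argument for the next lemma goes back to Thurston \cite{Th} and Bonahon \cite{Bo97}.

\begin{lem}\label{lm:lip}
On the closed cone of nonnegative weights of a maximal birecurrent track, $y\mapsto J(X,\lambda(y))$ is Lipschitz, locally uniformly in $X$.
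\end{lem}

\begin{proof}
For a train path $w$ with $r$ branches, let $y(w)$ be the mass of the leaves of $\lambda(y)$ which follow $w$. In the band complex defined by $y$, it is the length of an intersection of $r$ intervals, whose endpoints are linear forms in $y$ with coefficients $O(r)$. So $y\mapsto y(w)$ is $O(r)$-Lipschitz. For a given $y$, only $O(r)$ paths of length $r$ have positive mass, since the leaves issued from the cusps, followed along $r$ branches, cut the ties into $O(r)$ intervals. Therefore
\[
\sum_{|w|=r}|y(w)-y'(w)|\leq Cr^2|y-y'|.
\]

The derivative of the length of $\lambda(y)$ along a tangent vector to $\cT$ is the integral over $\lambda(y)$ of a smooth function on the projective tangent bundle of $X$. Cut each leaf at the orthogonal projections of the switches it passes through. The integral becomes that of a bounded function $\psi$ on bi-infinite train paths with a marked branch. Train paths lift to uniform quasi-geodesics, so $\psi$ varies by $O(e^{-\beta r})$ among paths which agree for $r$ branches on each side of the marked one, for some $\beta>0$.

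Write $\psi=\sum_r\psi_r$, where $\psi_r$ depends only on those $2r+1$ branches and is $O(e^{-\beta r})$. The integrals for $y$ and $y'$ then differ by $O\big(\sum_r r^2e^{-\beta r}\big)|y-y'|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:volume}]
By Lemma \ref{lm:lip}, the mixed derivative of $\ell_X(\lambda(y))$ in $X$ and $y$ is a locally bounded function. It is the derivative of $J(X,\lambda(y))$ in $y$. By Proposition \ref{pr:length}(2), it also agrees almost everywhere with the derivative of $\omega(G(X,y),\cdot)$ in $X$. By Proposition \ref{pr:length}(3), its determinant with respect to the Weil--Petersson and Thurston volumes has constant absolute value.

Finitely many closed cones cover $\cML$. The area formula for injective Lipschitz maps, applied in each fiber, shows that $J$ sends $dX\,d\lambda$ to a multiple of the symplectic volume of $T^*\cT$. By \cite{SS}, the bijection $(X,\lambda)\mapsto(E_{-\lambda}X,E_\lambda X)$ then sends $dX\,d\lambda$ to a multiple of $dX\,dY$.

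Precompose with $(X,\mu)\mapsto(E_{\mu/2}X,\mu/2)$. This map multiplies $dX\,d\mu$ by a constant, since earthquakes preserve the Weil--Petersson volume. We find that $(X,\mu)\mapsto(X,E_\mu X)$ sends $dX\,d\mu$ to $c_0\,dX\,dY$, which proves the proposition for almost every $X$. This last map is a homeomorphism. So for $\varphi$ continuous with compact support, $\int\varphi(E_\mu X)\,d\mu$ is continuous in $X$, and the result holds for every $X$.
\end{proof}

\subsection{Two earthquakes with the same endpoint.}

\begin{lem}\label{lm:wave}
Let $\delta$ be small, and let $X,X'\in\cT$ be joined by a path of $d_L$-diameter at most $\delta$. Let $Y\in\cT$ and $s=s(X,Y)$. Then
\[
|s(X',Y)-s|\leq C(\delta s+1).
\]
If $s$ is larger than a constant depending only on $g$, we also have
\[
d\big(p(X,Y),p(X',Y)\big)\leq C(\delta+1/s).
\]
\end{lem}

\begin{proof}
Let $(X_u)$ be the path, and write $\mu=\mu(X,Y)$, $\mu_u=\mu(X_u,Y)$ and $s_u=s(X_u,Y)$. Apply the second inequality of \eqref{eq:quake} to $X=E_{-\mu}Y$ and to $X_u=E_{-\mu_u}Y$. For every closed curve $\gamma$,
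\begin{align*}
|i(\mu_u,\gamma)-i(\mu,\gamma)|&\leq|\ell_{X_u}(\gamma)-\ell_X(\gamma)|+2\ell_Y(\gamma)\\
&\leq2\delta\,\ell_X(\gamma)+2\ell_Y(\gamma)\ \leq\ 2\delta\,i(\mu,\gamma)+3\ell_Y(\gamma).
\end{align*}
Replacing $\gamma$ by the Liouville current of $Y$ gives $|s_u-s|\leq2\delta s+C$. For $s$ large, the two estimates yield
\[
|i(\mu_u/s_u,\gamma)-i(\mu/s,\gamma)|\leq C(\delta+1/s)\,\big(\ell_Y(\gamma)+i(\mu/s,\gamma)\big).
\]
So the continuous path $u\mapsto p(X_u,Y)$ has $D$-diameter at most $C(\delta+1/s)$.
\end{proof}

Note that the constants do not depend on $Y$, which may be far out in the cusp of moduli space.

\section{Earthquakes from a given surface}

\subsection{Proof of Theorem \ref{tm:balls}.}

We may assume that $f$ has mean zero, that $\|f\|\leq1$, and that $T$ is large. For $X'\in\cT$ set
\[
I(X')=\int_{\ell_{X'}(\mu)\leq T}f\Big(E_\mu X',\frac{\mu}{\ell_{X'}(\mu)}\Big)\,d\mu=c_0\int_{s(X',Y)\leq T}f(p(X',Y))\,dY.
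\]
The second equality is Proposition \ref{pr:volume}. The measure in the last integral does not depend on $X'$.

For $\delta$ small, choose a smooth function $\chi\geq0$ on $\cT$ with $\int\chi\,dX'=1$ and with the following two properties. Every point of its support is joined to $X$ by a path of $d_L$-diameter at most $\delta$. The observable $\bar\chi=\sum_{\phi\in\Mod}\chi\circ\phi$ has norm at most $C_X\delta^{-n-1}$.

Let $X'$ be in the support of $\chi$. By Lemma \ref{lm:wave}, the domains of integration of $I(X)$ and $I(X')$ differ only within the set $\{Y~|~|s(X,Y)-T|\leq C(\delta T+1)\}$. By Proposition \ref{pr:volume}, this set has volume at most $C_XT^n(\delta+1/T)$. On the common part of the domains, the integrands differ by at most $C(\delta+1/s(X,Y))$. Thus
\[
|I(X')-I(X)|\leq C_XT^n(\delta+1/T).
\]

On the other hand, polar coordinates and unfolding show that $\int\chi(X')I(X')\,dX'$ is a fixed multiple of
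\[
\int_0^T t^{n-1}\left(\int\bar\chi\cdot(f\circ E^t)\,dm\right)dt.
\]
Let $\kappa_1<1$ be an exponent for which Theorem \ref{tm:mixing} holds. The last expression is then at most $C_X\delta^{-n-1}T^{n-\kappa_1}$ in absolute value. Altogether
\[
|I(X)|\leq C_XT^n\big(\delta+T^{-1}+\delta^{-n-1}T^{-\kappa_1}\big),
\]
and we take $\delta=T^{-\kappa_1/(n+2)}$. \qed

\subsection{Averages over short intervals of time.}

Let $f$ be an observable of mean zero with $\|f\|\leq1$. For $U\geq1$ set
\[
A_U(p)=\frac1U\int_0^Uf(E^tp)\,dt.
\]

\begin{lem}\label{lm:major}
There is $b>0$, depending only on $g$, such that for every large $U$ there is an observable $H\geq0$ with
\[
H\geq|A_U|\ \text{ everywhere on }\cP^\circ,\qquad\|H\|\leq2U^6,\qquad\int H\,dm\leq CU^{-b}.
\]
\end{lem}

\begin{proof}
Let $\delta=U^{-6}$ and $\delta_1=4/U$. Define
\[
H(p)=\max\Big\{0,\ \sup_{p'\in\cP^\circ}\big(|A_U(p')|-d(p,p')/\delta\big)\Big\}.
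\]
This function is invariant, $\delta^{-1}$-Lipschitz and bounded by $1$, and it dominates $|A_U|$ on $\cP^\circ$. Only the points $p'$ with $d(p,p')\leq\delta$ matter in the supremum.

Let $p\in\cG_\delta$, and let $p'$ be such a point. By Theorem \ref{tm:regular}(1), Theorem \ref{tm:mirz} and \eqref{eq:agy},
\[
d_\cQ\big(\Phi(E^tp),\Phi(E^tp')\big)\leq4U^2\sqrt\delta=\delta_1\qquad\text{for }0\leq t\leq U.
\]
Whenever $E^tp\in\cG_{\delta_1}$, Theorem \ref{tm:regular}(2) then gives $|f(E^tp)-f(E^tp')|\leq\sqrt{\delta_1}$. So, for $p\in\cG_\delta$,
\[
H(p)\leq|A_U(p)|+\sqrt{\delta_1}+\frac2U\,\big|\{t\in[0,U]~|~E^tp\notin\cG_{\delta_1}\}\big|.
\]
Since $m$ is invariant under the flow,
\[
\int H\,dm\leq\|A_U\|_2+\sqrt{\delta_1}+2\delta_1^a+\delta^a.
\]
Finally, Theorem \ref{tm:mixing} gives $\|A_U\|_2^2\leq CU^{-\kappa_1}$.
\end{proof}

\subsection{Proof of the main result.}

\begin{proof}[Proof of Theorem \ref{tm:main}]
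Fix $X$, and let $f$ be as above. Let $\kappa_2<1$ be an exponent for which Theorem \ref{tm:balls} holds. For $T$ large, set $U=T^{\kappa_2/7}$ and
\[
Z_T(\lambda)=\frac1T\int_{T/2}^T\big|A_U(E^t(X,\lambda))\big|\,dt.
\]
For $\nu_X$-almost every $\lambda$, the whole orbit of $(X,\lambda)$ lies in $\cP^\circ$. We can therefore bound $|A_U|$ by the observable $H$ of Lemma \ref{lm:major}, and apply Theorem \ref{tm:balls} to $H$. The weight $t^{n-1}$ is comparable to $T^{n-1}$ on $[T/2,T]$, so we get
\[
\int Z_T\,d\nu_X\leq C_X\big(U^{-b}+U^6T^{-\kappa_2}\big)\leq C_XT^{-2\kappa}
\]
for some $\kappa\in(0,1/2)$ depending only on $g$. By the Borel--Cantelli lemma, for almost every $\lambda$ we have $Z_T(\lambda)\leq T^{-\kappa}$ for all large $T$ of the form $2^k$.

The integrals of $f$ and of $A_U$ along any orbit segment differ by at most $U$. So for such $\lambda$ and $T$, and for every interval $I\subset[T/2,T]$,
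\[
\left|\int_If(E^t(X,\lambda))\,dt\right|\leq TZ_T(\lambda)+U\leq2T^{1-\kappa}.
\]
Summing over dyadic intervals gives the error term of the theorem.

For the last assertion, apply this to a countable family of observables which is dense among continuous functions with compact support on $\cP/\Mod$. The projection of $m$ to moduli space is proportional to $B(Y)\,dY$.
\end{proof}

\section{Anti-de Sitter manifolds}\label{sc:ads}

Mess \cite{Me} parametrized the maximal globally hyperbolic anti-de Sitter structures on $S\times\R$ by pairs $(X,Y)\in\cT\times\cT$, the left and right metrics. The lamination $\mu(X,Y)$ is twice the bending lamination of one boundary component of the convex core. Theorem \ref{tm:balls} thus says that, among the structures with a given left metric and with bending length at most $T$, the right metric equidistributes in moduli space as $T\to\infty$.

It also lets us count the structures whose left and right metrics are given up to marking. Let $V(X,Y)$ be the volume of the convex core. Bonsante, Seppi and Tamburelli \cite{BST} proved that $|V(X,Y)-s(X,Y)/4|$ is bounded in terms of $g$.

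\begin{cor}\label{cr:count}
There are $c_g,\kappa>0$, depending only on $g$, such that for all $X,Y\in\cT$, as $V\to\infty$,
\[
\#\{\phi\in\Mod~|~V(X,\phi Y)\leq V\}=c_g\,B(X)B(Y)\,V^{6g-6}+O(V^{6g-6-\kappa}).
\]
\end{cor}

\begin{proof}
By \cite{BST}, it suffices to estimate the number $N(T)$ of $\phi$ with $s(X,\phi Y)\leq T$. Let $\chi$ be a bump function as in the proof of Theorem \ref{tm:balls}, now centered at $Y$, and set
\[
\Sigma(T)=\int_{s(X,Y')\leq T}\bar\chi(Y')\,dY'=\sum_\phi\int_{s(X,\phi Y')\leq T}\chi(Y')\,dY'.
\]
Lemma \ref{lm:wave} holds equally for left earthquakes. Applying it to those from $\phi Y$ and $\phi Y'$ to $X$, we find that $\Sigma(T)$ lies between the values of $N$ at $T\pm C(\delta T+1)$.

By Proposition \ref{pr:volume} and Theorem \ref{tm:balls},
\[
c_0\,\Sigma(T)=B(X)\,T^n\Big(\int\bar\chi\,dm+O(\delta^{-n-1}T^{-\kappa_2})\Big).
\]
The function $\log B$ is $n$-Lipschitz for $d_L$, so $\int\bar\chi\,dm$ is a fixed multiple of $B(Y)(1+O(\delta))$. Take $\delta=T^{-\kappa_2/(n+2)}$.
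\end{proof}

This count is a close relative of those of Rafi and Souto \cite{RS} for geodesic currents, and of their effective versions by Arana-Herrera \cite{Ar}, which are proved by different methods.

\section{Some remarks}

\subsubsection*{Surfaces with geodesic boundary.}

We have only treated closed surfaces. For a surface with boundary, an earthquake whose leaves spiral onto the boundary changes the boundary lengths, and the corresponding orbit in the enhanced Teichm\"uller space of \cite{BKS} is not recurrent. The natural setting is therefore that of fixed boundary lengths and laminations with compact support in the interior. There, the analogue of Theorem \ref{tm:thurston} is provided by \cite{BKS}. We expect Theorems \ref{tm:main} and \ref{tm:mixing} to hold in that setting, with Corollary \ref{cr:count} becoming a count of multi-black holes. This would require versions of Theorem \ref{tm:mirz} and Proposition \ref{pr:volume} which are not proved here.

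\subsubsection*{The exponents.}

All our exponents can be computed from $g$ and from the spectral gap in \eqref{eq:ratner}, but they are certainly not optimal. Together with \cite{Bx}, Theorem \ref{tm:mixing} determines the type of decay and not its exact order.

\subsubsection*{Other questions.}

For a given $X$, does the set of directions whose earthquake path fails to equidistribute have Hausdorff dimension less than $6g-7$? Is Theorem \ref{tm:balls} true for spheres in place of balls? The method used here needs an average over the radius, because moving the center by $\delta$ changes the length of an earthquake by a factor $1+O(\delta)$.

\end{document}
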